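\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Steady Euler flows with an arbitrary force]{On Steady Euler Flows with an Arbitrary Force in a Multi-Dimensional Domain with a Small Opening}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{steady Euler system; arbitrary force; potential flows; stagnation points; existence}
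\subjclass[2020]{35Q31, 76B03, 35J05, 35B38}

\begin{abstract}
We study the steady incompressible Euler system with a given body force in a smooth bounded domain of $\R^n$, $n\ge3$, whose boundary is impermeable outside an open set $\Sigma$. We prove that a smooth solution exists for every smooth force as soon as $\Sigma$ meets each component of the boundary. The opening $\Sigma$ may be arbitrarily small and the domain may have any topology. This extends the planar theorems of Coron and Glass to dimension three and higher. The main point is to find an initial approximation at which the linearized problem has no solvability condition, namely a potential flow through $\Sigma$ without stagnation points. The complex-analytic tools of the plane are not available, and we construct this flow from harmonic waves concentrated along hypersurfaces. A nonlinear iteration starting from it converges to a solution.
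\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We ask whether a given body force can be balanced by a steady flow of an ideal fluid in a vessel that is closed except for a small opening. Let $\Omega\subset\R^n$ be bounded, open and connected, with $C^\infty$ boundary and outer unit normal $\nu$. The flow is governed by the Euler system
\begin{equation}\label{euler}
(u\cdot\nabla)u+\nabla p=f,\qquad \di u=0,
\end{equation}
where $u$ is the velocity, $p$ the pressure and $f$ the force. The fluid may cross a relatively open set $\Sigma\subset\partial\Omega$. On the wall $\Gamma:=\partial\Omega\setminus\Sigma$ it satisfies the slip condition
\begin{equation}\label{slip}
u\cdot\nu=0.
\end{equation}

\subsection{Steady potential flows and solvability conditions}

For $f=0$, every harmonic function $\phi$ with $\partial_\nu\phi=0$ on $\Gamma$ gives a solution $u=\nabla\phi$, $p=-\frac12|\nabla\phi|^2$. The system is invariant under $(u,p,f)\mapsto(\lambda u,\lambda^2p,\lambda^2f)$. Hence any force is a small perturbation relative to a sufficiently fast potential flow. Whether this perturbation can be absorbed depends on the choice of $\phi$.

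\begin{rem}
Some opening is needed. If $\Omega$ is the unit ball and $\Sigma=\emptyset$, then multiplying \eqref{euler} by $e=(-x_2,x_1,0,\dots,0)$ gives $\int_\Omega f\cdot e\,dx=0$. So there is no solution for $f=e$.
\end{rem}

\begin{rem}\label{rem:stag}
A stagnation point of $\nabla\phi$ imposes solvability conditions on $f$. For $n=3$ the vorticity equation linearized at $\nabla\phi$ is
\[
(\nabla\phi\cdot\nabla)\omega-(\nabla^2\phi)\,\omega=\curl f .
\]
Suppose that $\nabla\phi(x_0)=0$, that $A=\nabla^2\phi(x_0)$ is invertible, and that $\curl f(x_0)=0$. A smooth solution then has $\omega(x_0)=0$, and differentiation shows that $\nabla\curl f(x_0)$ is a commutator with $A$. Its diagonal in an eigenbasis of $A$ must therefore vanish.
\end{rem}

\subsection{The steady flow problem with an arbitrary force}

Throughout the paper we assume that
\begin{equation}\label{hyp}
n\ge3,\quad\text{and $\Sigma$ meets every connected component of $\partial\Omega$.}
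\end{equation}

\medskip
\noindent\textbf{The Problem \textit{SF}.} Given $f\in C^\infty(\overline\Omega;\R^n)$, find $(u,p)$, smooth on $\overline\Omega$, such that:
\begin{enumerate}
\item the Euler system \eqref{euler} holds in $\Omega$;
\item the slip condition \eqref{slip} holds on $\Gamma$.
\end{enumerate}
\medskip

Let $k_0$ be the smallest integer greater than $\frac n2+1$.

\begin{thm}\label{thm:main}
Assume \eqref{hyp}. Then the problem \textit{SF} has a solution for every $f\in C^\infty(\overline\Omega;\R^n)$.

More precisely, there are a harmonic function $\phi\in C^\infty(\overline\Omega)$ and a constant $C_*$, depending only on $\Omega$ and $\Sigma$, with the following property. For every $\lambda>0$ with $\lambda^2\ge C_*\|f\|_{H^{k_0+1}(\Omega)}$ there is a solution such that
\begin{equation}\label{mainest}
\|u-\lambda\nabla\phi\|_{H^{k_0+1}(\Omega)}\le C_*\lambda^{-1}\|f\|_{H^{k_0+1}(\Omega)},
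\qquad u\cdot\nabla\phi>0\ \text{ on }\overline\Omega .
\end{equation}
\end{thm}

\begin{rem}
By approximation and compactness, \eqref{mainest} also gives a classical solution for every $f\in H^{k_0+1}(\Omega)$. The condition on $\Sigma$ in \eqref{hyp} is the one under which the planar theorem holds, and in the plane it is necessary \cite{Gl03}. We do not decide whether it is necessary for $n\ge3$.
\end{rem}

In view of Remark \ref{rem:stag}, the main difficulty is to find a potential flow which obeys the slip condition on almost the whole boundary and has no stagnation point. In the plane the complex velocity is holomorphic, and zeros can be avoided by taking exponentials. For $n\ge3$ there is no such representation, and a nondegenerate zero of $\nabla\phi$ survives every small perturbation.

We start instead from a function $\psi$ that has no critical point and satisfies the boundary condition, but is not harmonic. We concentrate its Laplacian on finitely many disjoint hypersurfaces that avoid the wall. Runge approximation then gives a harmonic function which is close to $\psi$ outside thin layers around them, and uncontrolled inside. In each layer we add a harmonic wave modelled on the entire function $\exp(e^w)$. The wave is negligible outside the layer and dominates in its core. In between, its gradient lies to leading order in a two-dimensional plane that does not contain $\nabla\psi$. This is where $n\ge3$ is used. Once the potential flow is known, the force is absorbed by an iteration in a slightly larger domain.

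The problem \textit{SF} was solved for simply connected planar domains by Coron \cite{Co}, to whom the idea of perturbing a fast potential flow is due. Glass \cite{Gl03} solved it for all smooth bounded planar domains, and Glass and Mucha \cite{GM} studied the corresponding inviscid limit in simply connected ones. In three dimensions, Glass \cite{Gl00} proved exact boundary controllability under \eqref{hyp}, using potential flows that depend on time. Steady rotational flows with inflow and outflow were constructed by Alber \cite{Al}, and later in \cite{TX,Se} among others, near a reference flow which is assumed to have no stagnation point. To our knowledge, existence for an arbitrary force and an arbitrary opening was open in every dimension $n\ge3$, even for a ball. Concerning critical points, the classical planar result is that of Gunning and Narasimhan \cite{GN}. For the different behaviour of elliptic equations in higher dimensions, see \cite{ABD,AC}.

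Several of our tools are classical. The waves are progressing waves in the sense of Ludwig \cite{Lu} and Hamada \cite{Ha}, with a profile of Mittag-Leffler type. They are made exact by a Carleman estimate, as are the complex geometrical optics solutions of \cite{KSU}. The iteration uses the impulse form of the Euler system \cite{Os} and energy estimates for symmetric positive systems \cite{Fr}.

\subsection{Organization of the paper}

Section 2 reformulates the problem \textit{SF} and reduces Theorem \ref{thm:main} to two statements, one on the initial approximation and one on the nonlinear problem. Section 3 constructs the harmonic waves, and Section 4 uses them to obtain the initial approximation. Section 5 sets up the iteration and solves its linear step. Section 6 proves that the iteration converges.

\section{Reformulation in an Enlarged Domain and Main Results}

\subsection{The enlarged domain and the impulse}\label{ss:enl}

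Take a small $\beta\in C_c^\infty(\Sigma)$, $\beta\ge0$, which does not vanish identically on any component of $\partial\Omega$. Let $D\supset\Omega$ be the smooth domain bounded by $\{x+\beta(x)\nu(x):x\in\partial\Omega\}$. We call $D$ an \emph{enlargement} of $\Omega$ through $\Sigma$. The compact set
\[
\Gamma_1:=\partial\Omega\cap\partial D=\{\beta=0\}
\]
is a neighborhood of $\Gamma$ in $\partial\Omega$, and the two outer normals agree on it. Every component of $\partial D$ contains points outside $\overline\Omega$.

Choose an open set $\Sigma'\subset\partial D$ which meets every component of $\partial D$ and whose closure is disjoint from $\overline\Omega$. Choose $\chi=\chi_0^2$, where $\chi_0\in C^\infty(\overline D;[0,1])$ equals $1$ on $\overline\Omega$ and $0$ on $\Sigma'$.

We identify vector fields with $1$-forms and write
\[
(\cL_Xm)_i=\sum_l\big(X_l\partial_lm_i+m_l\partial_iX_l\big),\qquad (dm)_{ij}=\partial_im_j-\partial_jm_i .
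\]
Let $\PP$ be the Leray projection in $D$. Thus $m-\PP m$ is a gradient, $\di\PP m=0$, and $\PP m\cdot\nu=0$ on $\partial D$. Let $\phi\in C^\infty(\overline D)$ be harmonic, with $\partial_\nu\phi=0$ on $\partial D\setminus\Sigma'$.

\medskip
\noindent\textbf{The Problem \textit{SI}.} Given $g\in C^\infty(\overline D;\R^n)$, find the impulse $m\in C^\infty(\overline D;\R^n)$ such that
\begin{equation}\label{imp}
\cL_Xm+(1-\chi)m=g\quad\text{in }D,\qquad X=\chi(\nabla\phi+\PP m).
\end{equation}
\medskip

No boundary condition is imposed, since $X$ is tangent to all of $\partial D$.

\begin{lem}\label{lem:red}
If $m$ solves \textit{SI} and $g=\lambda^{-2}f$ in $\Omega$, then $u=\lambda(\nabla\phi+\PP m)$ solves \textit{SF} with a suitable pressure.
\end{lem}

\begin{proof}
Write $b:=\nabla\phi+\PP m=m+\nabla q$. Then $\di b=0$, and $b\cdot\nu=0$ on $\Gamma\subset\partial D\setminus\Sigma'$. In $\Omega$ we have $\chi=1$, so
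\[
(b\cdot\nabla)b+\tfrac12\nabla|b|^2=\cL_bb=\cL_bm+\cL_b\nabla q=g+\nabla(b\cdot\nabla q).
\]
Take $p=\lambda^2(\frac12|b|^2-b\cdot\nabla q)$.
\end{proof}

\subsection{The problem for the initial approximation}

The function $\phi$ is still at our disposal. It will be chosen by solving the following problem for the pair $(D,\Sigma')$.

\medskip
\noindent\textbf{The Problem \textit{PF} for a pair $(\Omega,\Sigma)$.} Find $\phi\in C^\infty(\overline\Omega)$ such that:
\begin{enumerate}
\item $\Delta\phi=0$ in $\Omega$;
\item $\partial_\nu\phi=0$ on $\partial\Omega\setminus\Sigma$;
\item $\nabla\phi\ne0$ at every point of $\overline\Omega$.
\end{enumerate}

\subsection{Main results}

\begin{thm}\label{thm:pot}
The problem \textit{PF} has a solution for every pair $(\Omega,\Sigma)$ satisfying \eqref{hyp}.
\end{thm}

\begin{rem}
Here the condition on $\Sigma$ is necessary. On a component of $\partial\Omega$ disjoint from $\Sigma$, a maximum point of $\phi$ would be a critical point.
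\end{rem}

\begin{thm}\label{thm:nl}
Let $\phi$ solve \textit{PF} for $(D,\Sigma')$. There are $\sigma_0,C>0$ such that, for every smooth $g$ with $\|g\|_{H^{k_0+1}(D)}\le\sigma_0$, the problem \textit{SI} has a smooth solution with
\[
\|\PP m\|_{H^{k_0+1}(D)}\le C\|g\|_{H^{k_0+1}(D)} .
\]
\end{thm}

To deduce Theorem \ref{thm:main}, extend $f$ smoothly to $\overline D$ by an extension operator bounded in $H^{k_0+1}$, and put $g=\lambda^{-2}f$. Apply Theorem \ref{thm:pot} to $(D,\Sigma')$, then Theorem \ref{thm:nl} and Lemma \ref{lem:red}. The second property in \eqref{mainest} follows from the Sobolev embedding if $C_*$ is large.

\section{The Elliptic Sub-problem: Harmonic Waves Along a Hypersurface}

Let $\Omega\Subset\cO_1\Subset\cO\subset\R^n$ be open sets. Let $s,z$ be real analytic functions in $\cO$ with linearly independent gradients, and put $M=\{z=0\}$. The dot product is extended bilinearly to complex vectors.

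\begin{thm}\label{thm:wave}
There are a bounded open neighborhood $\cV$ of $M\cap\overline{\cO_1}$ and smooth complex functions $w=\xi+i\eta$ and $\mu$ near $\overline\cV$ such that
\begin{gather}
\nabla w\cdot\nabla w=0,\quad \nabla w\ne0,\quad |\mu|\ge\tfrac12\quad\text{on }\overline\cV,\label{eik}\\
w=s,\quad \spn\{\nabla\xi,\nabla\eta\}=\spn\{\nabla s,\nabla z\}\quad\text{on }M\cap\overline\cV,\label{onM}
\end{gather}
and the following holds. For $\eps,\tau>0$ set
\begin{gather*}
h=\re e^{w/\eps},\qquad \cR=\{x\in\cV\cap\cO_1:\ |\eta|<\tfrac{\pi\eps}2,\ h>\tfrac12\},\\
E(\zeta)=\exp\big(\tau(e^{\zeta/\eps}-1)\big),\qquad\text{so that}\quad |E(w)|=e^{\tau(h-1)} .
\end{gather*}
\begin{enumerate}
\item[(i)] For small $\eps$, the set $\overline\cR$ lies in any prescribed neighborhood of $M\cap\overline{\cO_1}\cap\{s\ge0\}$. Moreover $\nabla h\neq0$ on $\overline\cR$, and $h=\frac12$ on $\partial\cR\cap\cO_1$.
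\item[(ii)] For each small $\eps$ and all large $\tau$ there is $V_\tau\in C^\infty(\overline\Omega;\mathbb C)$, vanishing outside $\cR$, such that
\begin{align}
|\Delta V_\tau|&\le Ce^{-\tau/8}&&\text{on }\overline\Omega,\label{w1}\\
|\nabla V_\tau|&\le Ce^{-\tau/8}&&\text{on }\overline\Omega\cap\cR\cap\{h\le\tfrac34\},\label{w2}\\
|\nabla V_\tau-\mu E(w)\nabla w|&\le C\tau^{-1}|E(w)|&&\text{on }\overline\Omega\cap\cR\cap\{h\ge\tfrac34\}.\label{w3}
\end{align}
The constant $C$ may depend on $\eps$, but not on $\tau$.
\end{enumerate}
\end{thm}

\begin{proof}
The proof has four steps.

\textbf{Step 1: the phase and a kernel.} The tangential gradient $\nabla_Ms$ does not vanish. By the Cauchy--Kovalevskaya theorem, $\nabla w\cdot\nabla w=0$ has a unique analytic solution near $M$ with
\[
w=s,\qquad \nabla w=\nabla_Ms+i|\nabla_Ms|\frac{\nabla z}{|\nabla z|}\qquad\text{on }M.
\]
This gives \eqref{onM}. Close to $M$ we have $\nabla w\ne0$, and $\eta$ vanishes only on $M$. The equation says that $\nabla\xi$ and $\nabla\eta$ are orthogonal and have the same length.

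Next we construct a holomorphic function $K(x,\zeta)$, for $\zeta\in\mathbb C$ near $w(x)$, such that
\begin{equation}\label{K}
\Delta_xK=0,\qquad K(x,w(x))=0,\qquad K(x,\zeta)=w(x)-\zeta\ \text{ if }z(x)=0 .
\end{equation}
Near $x_0\in M$ complete $s,z$ to analytic coordinates $(s,z,y)$. Then $(t,z,y,\zeta)$, with $t=w(x)-\zeta$, are holomorphic coordinates near $(x_0,s(x_0))\in\mathbb C^{n+1}$. In these coordinates the coefficient of $\partial_t^2$ in $\Delta_x$ is $\nabla w\cdot\nabla w=0$, and that of $\partial_t\partial_z$ is $2\nabla w\cdot\nabla z\ne0$. So, for $Y=K-t$, \eqref{K} is a Goursat problem
\[
\partial_t\partial_zY=\sum_{|\alpha|\le2}a_\alpha\partial^\alpha Y+a,\qquad Y=0\ \text{ on }\{t=0\}\cup\{z=0\},
\]
with holomorphic coefficients, where the sum contains neither $\partial_t^2$ nor $\partial_t\partial_z$. By \cite[Theorem 5.1.1]{Ho}, such a problem has exactly one germ of holomorphic solution if $\sum_{|\alpha|=2}|a_\alpha|$ is small enough at the base point. We achieve this by using $B^2t$ and $Bz$ as variables, with $B$ large.

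By uniqueness these germs fit together along $M\cap\overline{\cO_1}$. Hence there are $\cV$ and $r>0$ such that $K$ is defined and satisfies \eqref{K} near the set $\{x\in\overline\cV,\ |\zeta-w(x)|\le r\}$. Put $\mu(x)=-\partial_\zeta K(x,w(x))$. Differentiating the second identity in \eqref{K} gives
\begin{equation}\label{gradK}
(\nabla_xK)(x,w(x))=\mu\nabla w .
\end{equation}
Since $\mu=1$ on $M$, we may shrink $\cV$ so that \eqref{eik} holds and $\eta\neq0$ on $\overline\cV\setminus M$. The objects $\cV,w,K,r$ do not depend on $\eps$.

On $\overline\cR$ we have $|\eta|\le\frac{\pi\eps}2$ and $\xi\ge-\eps\log2$. The first assertion of (i) follows by compactness. In particular $\overline\cR\subset\cV$ for small $\eps$. Since $h=0$ where $|\eta|=\frac{\pi\eps}2$, we get $h=\frac12$ on $\partial\cR\cap\cO_1$. Finally, with $\Psi=e^{w/\eps}$,
\begin{equation}\label{gradh}
\eps|\nabla h|=|\Psi||\nabla\xi|>0 .
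\end{equation}

\textbf{Step 2: a Carleman weight.} We use H\"ormander's estimate (\cite[Theorem 8.3.1]{Ho}, see also \cite{LL}) in the following form. Let $\Phi$ be smooth near $\overline\cR$. Suppose that on $\overline\cR$ we have $\nabla\Phi\ne0$ and
\begin{equation}\label{pc}
\nabla^2\Phi(e_1,e_1)+\nabla^2\Phi(e,e)>0
\end{equation}
for $e_1=\nabla\Phi/|\nabla\Phi|$ and all unit vectors $e\perp e_1$. Then $\|e^{\tau\Phi}\rho\|_{L^2}\le C\|e^{\tau\Phi}\Delta\rho\|_{L^2}$ for all $\rho\in C_c^\infty(\cR)$ and all large $\tau$. By the Hahn--Banach theorem, for each $F\in L^2(\cR)$ there is then $q$ with
\begin{equation}\label{solv}
\Delta q=F\ \text{ in }\cR,\qquad \|e^{-\tau\Phi}q\|_{L^2(\cR)}\le C\|e^{-\tau\Phi}F\|_{L^2(\cR)} .
\end{equation}

Write $\Psi\nabla w=|\Psi||\nabla\xi|(e_1+ie_2)$, with $e_1,e_2$ real and orthonormal. Then $e_1=\nabla h/|\nabla h|$ and
\[
\nabla^2\Psi=\eps^{-2}\,\overline\Psi\,|\nabla\xi|^2(e_1+ie_2)\otimes(e_1+ie_2)+\eps^{-1}\Psi\nabla^2w .
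\]
For a unit vector $e\perp e_1$ it follows that, on $\overline\cR$,
\[
\nabla^2h(e_1,e_1)+\nabla^2h(e,e)\ge\eps^{-2}|\nabla\xi|^2h\big(1-(e\cdot e_2)^2\big)-C_1|\nabla h|\ge-C_1|\nabla h|,
\]
where $C_1=2\max_{\overline\cV}|\nabla^2w|/\min_{\overline\cV}|\nabla\xi|$. Define the constants
\[
\Lambda=\frac{C_1+1}{\min_{\overline\cV}|\nabla\xi|},\qquad L=\max_{\overline\cV}|\xi|,\qquad\theta=\tfrac12e^{-\Lambda L},
\]
which do not depend on $\eps$, and put
\[
\Phi=G(h):=\theta h^{1+\Lambda\eps}-1 .
\]
We have $G''/G'=\Lambda\eps/h$, and $\eps|\nabla h|\ge h|\nabla\xi|$ by \eqref{gradh}. So the left side of \eqref{pc} is at least $G'|\nabla h|(\Lambda|\nabla\xi|-C_1)>0$.

From now on $\eps$ is fixed and so small that
\begin{equation}\label{epsilon}
\Lambda\eps\le1,\qquad \pi\eps<\tfrac r2,\qquad 4e^{-r/(2\eps)}\le\theta .
\end{equation}
Since $\frac12\le h\le e^{L/\eps}$ on $\overline\cR$, we have $\frac12\le h^{\Lambda\eps}\le e^{\Lambda L}$ there. Therefore
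\begin{equation}\label{Phi}
\tfrac\theta2h-1\le\Phi\le\tfrac12h-1,\qquad e^{-\tau}\le e^{\tau\Phi}\le e^{-\tau/4}|E(w)| .
\end{equation}

\textbf{Step 3: an approximate wave.} For $x\in\cR$ let $b^\pm(x)=\xi(x)\pm\frac{i\pi\eps}2$, and define
\[
v^\pm(x)=\int_{b^\pm(x)}^{w(x)}K(x,\zeta)E'(\zeta)\,d\zeta ,
\]
the integral being taken along the vertical segment. On the lines $\operatorname{Im}\zeta=\pm\frac{\pi\eps}2$ we have $|E|=e^{-\tau}$. By \eqref{K},
\begin{equation}\label{gradv}
\nabla v^\pm=\int_{b^\pm}^w\nabla_xK\,E'\,d\zeta-K(x,b^\pm)E'(b^\pm)\nabla\xi .
\end{equation}
Take the divergence. The integral of $\Delta_xK\,E'$ vanishes. The contribution of the upper limit is $\mu E'(w)\nabla w\cdot\nabla w=0$, by \eqref{gradK}. Only terms evaluated at $b^\pm$ remain, so
\begin{equation}\label{lapv}
|\Delta v^\pm|\le C\tau^2e^{-\tau}.
\end{equation}

If $\pm\eta(x)\ge0$, then $|E(\zeta)|\le|E(w)|$ on the segment defining $v^\pm(x)$. Integrate by parts twice in \eqref{gradv}, using $E=\eps\tau^{-1}e^{-\zeta/\eps}E'$ the second time. With \eqref{gradK} and \eqref{Phi} this gives
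\begin{equation}\label{asy}
|v^\pm|\le C\tau|E(w)|,\qquad |\nabla v^\pm-\mu E(w)\nabla w|\le C\tau^{-1}|E(w)|
\end{equation}
wherever $\pm\eta\ge0$.

We now compare $v^+$ and $v^-$ where $|\eta|\le\frac{\pi\eps}3$. There $|\Psi|\le2h$. The difference $v^--v^+$ is the integral of $KE'$ from $b^-$ to $b^+$. Up to $O(\tau e^{-\tau})$, its gradient is the integral of $\nabla_xK\,E'$ along the same path. By Cauchy's theorem we may instead integrate along the other three sides of the rectangle
\[
\xi-\tfrac r2\le\re\zeta\le\xi,\qquad|\operatorname{Im}\zeta|\le\tfrac{\pi\eps}2 ,
\]
which lies in the disc $|\zeta-w|<r$. On the horizontal sides $|E|=e^{-\tau}$. On the left side, by \eqref{epsilon} and \eqref{Phi},
\[
|E|\le\exp\big(\tau(e^{-r/(2\eps)}|\Psi|-1)\big)\le\exp\big(\tau(\tfrac\theta2h-1)\big)\le e^{\tau\Phi}.
\]
Hence
\begin{equation}\label{diff}
|v^+-v^-|+|\nabla(v^+-v^-)|\le C\tau e^{\tau\Phi}\qquad\text{where }|\eta|\le\tfrac{\pi\eps}3 .
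\end{equation}
Let $\vartheta$ be smooth, equal to $0$ on $(-\infty,-\frac\pi3]$ and to $1$ on $[\frac\pi3,\infty)$. Put $v=v^-+\vartheta(\eta/\eps)(v^+-v^-)$. By \eqref{Phi} and \eqref{lapv}--\eqref{diff}, on all of $\cR$ we have
\begin{equation}\label{v}
|\Delta v|\le C\tau^2e^{\tau\Phi},\quad |v|\le C\tau|E(w)|,\quad|\nabla v-\mu E(w)\nabla w|\le C\tau^{-1}|E(w)| .
\end{equation}

\textbf{Step 4: the correction.} Let $q$ solve \eqref{solv} with $F=\Delta v$. Then $q$ is smooth in $\cR$, and $\|e^{-\tau\Phi}q\|_{L^2(\cR)}\le C\tau^2$. By (i), the set $\overline\Omega\cap\cR\cap\{h\ge\frac58\}$ is a compact subset of $\cR$. Apply the interior estimate for the Poisson equation in balls of radius $1/\tau$ centered in this set. In such a ball $\tau\Phi$ has bounded oscillation, so on this set
\[
|q|+|\nabla q|\le C\tau^{\frac n2+3}e^{\tau\Phi}\le C\tau^{\frac n2+3}e^{-\tau/4}|E(w)| .
\]
Let $\vartheta_1$ be smooth, equal to $0$ on $(-\infty,\frac58]$ and to $1$ on $[\frac34,\infty)$. Define $V_\tau=\vartheta_1(h)(v-q)$ in $\overline\Omega\cap\cR$, and $V_\tau=0$ elsewhere in $\overline\Omega$. The function $v-q$ is harmonic, and $|E(w)|\le e^{-\tau/4}$ where $h\le\frac34$. So \eqref{w1}--\eqref{w3} follow from \eqref{v}.
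\end{proof}

\section{The Initial Approximation}

In this section we prove Theorem \ref{thm:pot}. Let $D$ be an enlargement of $\Omega$ through $\Sigma$, and let $\Gamma_1=\partial\Omega\cap\partial D$, as in Section \ref{ss:enl}.

\subsection{Coordinates adapted to the wall}

We use the Smale--Hirsch--Gromov theorem in its relative form \cite[\S7.2]{EM}. Let $V$ be a $k$-manifold without boundary, and let $B\subset V$ be closed, possibly empty. Suppose that every component of $V\setminus B$ contains a path leaving all compact subsets of $V$. Let $W\subset\R^k$ be open, let $\iota_0:V\to W$ be smooth, and let $A:TV\to\R^k$ be a continuous fibrewise isomorphism equal to the differential of $\iota_0$ near $B$. Then there is an immersion $\iota:V\to W$, equal to $\iota_0$ near $B$, whose differential is homotopic to $A$ through fibrewise isomorphisms.

\begin{lem}\label{lem:coord}
There are smooth real functions $\tilde s,\tilde z,\psi$ near $\overline\Omega$, with everywhere linearly independent gradients, such that
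\[
\tilde s>0\ \text{ in }\Omega,\qquad \tilde s=0\ \text{ and }\ \partial_\nu\psi=0\ \text{ on }\Gamma_1 .
\]
\end{lem}

\begin{proof}
On each component of $\partial D$ pick a point $x_i\notin\overline\Omega$, and let $Z=\partial D\setminus\{x_i\}_i$. This $(n-1)$-manifold has no compact component, so it has the homotopy type of a complex of dimension at most $n-2$. Hence the map $-\nu:Z\to S^{n-1}$ is homotopic to the constant $\mathbf e_1=(1,0,\dots,0)$. Lifting the homotopy gives $R:Z\to SO(n)$, homotopic to the constant map $I$, with $R(-\nu)=\mathbf e_1$. Then $R$ maps $TZ$ isomorphically onto $\mathbf e_1^\perp=\R^{n-1}$. The theorem above, with $B=\emptyset$, gives an immersion $J:Z\to\R^{n-1}$ whose differential is homotopic to $R|_{TZ}$.

Let $\varrho$ be the signed distance to $\partial D$, positive in $D$, and let $\mathrm{pr}$ be the nearest point projection onto $\partial D$. For small $\varrho_0$ the map $\iota_0=(\varrho,J\circ\mathrm{pr})$ is a local diffeomorphism of the tube
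\[
\{|\varrho|<3\varrho_0,\ \mathrm{pr}\in Z\}\cong Z\times(-3\varrho_0,3\varrho_0).
\]
Its Jacobian matrix is homotopic to $I$ as a map into $GL(n)$, because along $Z$ it is homotopic to $R$.

Let $V$ be $D$ with the segments $\{x_i-t\nu(x_i):0<t\le3\varrho_0\}$ removed. For small $\varrho_0$ these segments miss $\overline\Omega$. Let $B=V\cap\{\varrho\le\varrho_0\}$ and $W=\{x\in\R^n:x\cdot\mathbf e_1>0\}$. The Jacobian matrix of $\iota_0$ on $V\cap\{\varrho\le2\varrho_0\}$ extends, by the homotopy, to a map $A:V\to GL(n)$. Since $W$ is convex, $\iota_0$ extends from that set to a smooth map $V\to W$. The set $V\setminus B$ is connected and contains paths tending to the removed segments. So there is an immersion $\iota:V\to W$ equal to $\iota_0$ on $B$.

Extended across $Z$ by $\iota_0$, the map $\iota$ is a local diffeomorphism near $\overline\Omega$. Its first three components have the required properties.
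\end{proof}

Fix a bounded open set $\cO\supset\overline\Omega$ such that these functions are defined near $\overline\cO$, and fix $c_0>0$ with
\begin{equation}\label{c0}
\dist\big(\nabla\psi,\spn\{\nabla\tilde s,\nabla\tilde z\}\big)>4c_0\qquad\text{on }\overline\cO .
\end{equation}
Fix also $\beta_0\in C^\infty(\partial\Omega)$, supported in $\Gamma_1$ and equal to $1$ on $\Gamma$, and $\beta_1\in C_c^\infty(\Sigma)$ with integral $1$. Let $\|\cdot\|_\partial$ be the norm of the space of traces of $W^{1,2n}(\Omega)$ on $\partial\Omega$. Let $\cN$ be the fundamental solution of $\Delta$ in $\R^n$.

In the rest of this section $\delta>0$ is a small number, and $C$ denotes constants that depend only on the objects fixed so far. The parameters are chosen in the order $\delta,\ell,\eps,\tau$.

\subsection{Concentration of the Laplacian on hypersurfaces}

\begin{lem}\label{lem:layers}
For each $\delta>0$ there are an open set $\cO_1$ with $\Omega\Subset\cO_1\Subset\cO$, polynomials $s,z$, a number $\ell>0$, a compact set $S\subset\Omega\cap\{z\in\ell\mathbb Z\}$ and a harmonic function $\psi_2$ in $\cO_1\setminus S$ such that:
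\begin{enumerate}
\item[(a)] $\nabla s,\nabla z$ are independent on $\overline\cO$, and \eqref{c0} holds with $s,z$ in place of $\tilde s,\tilde z$;
\item[(b)] $s<-1$ on $\Gamma_1$, and $s>1$ on $S$;
\item[(c)] $|\nabla\psi_2-\nabla\psi|\le C\delta$ on $\overline\Omega\setminus S$, and $\|\beta_0\partial_\nu\psi_2\|_\partial\le C\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\kappa\in C_c^\infty(\Omega)$ and $\cO_1$ such that $\|(1-\kappa)\Delta\psi\|_{L^{2n}(\cO_1)}\le\delta$. For large $a$, the function $a\tilde s-2$ equals $-2$ on $\Gamma_1$ and exceeds $1$ on $\supp\kappa$. Let $s$ and $z$ be polynomials close to $a\tilde s-2$ and $\tilde z$ in $C^1(\overline\cO)$. Then (a) and (b) hold with $S=\supp\kappa\cap\{z\in\ell\mathbb Z\}$, for any $\ell$.

Let $P$ be the $1$-periodic function with $P(t)=\frac12t(1-t)$ on $[0,1]$, so that $P''=-1$ off $\mathbb Z$. Put
\[
\psi_1=\psi+\ell^2P(z/\ell)\,\frac{\kappa\Delta\psi}{|\nabla z|^2}.
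\]
This function is smooth in $\cO_1\setminus S$. Uniformly on that set, as $\ell\to0$,
\[
\nabla\psi_1=\nabla\psi+O(\ell),\qquad\Delta\psi_1=(1-\kappa)\Delta\psi+O(\ell).
\]
Let $F=\Delta\psi_1$ in $\cO_1\setminus S$, and $F=0$ elsewhere. Fix $\ell$ so small that $|\nabla\psi_1-\nabla\psi|\le\delta$ and $\|F\|_{L^{2n}}\le2\delta$. Then $\psi_2=\psi_1-\cN*F$ is harmonic in $\cO_1\setminus S$. By the Calder\'on--Zygmund inequality, $\|\cN*F\|_{W^{2,2n}(\Omega)}\le C\delta$. Since $\psi_1=\psi$ near $\partial\Omega$ and $\beta_0\partial_\nu\psi=0$, the embedding and trace theorems give (c).
\end{proof}

Only finitely many hypersurfaces $M_j=\cO\cap\{z=j\ell\}$ meet $S$. Apply Theorem \ref{thm:wave} to each of them, with $z-j\ell$ in place of $z$ and with a common $\eps$. Denote the resulting objects by $w_j=\xi_j+i\eta_j$, $\mu_j$, $h_j$, $\cR_j$ and $V_{j,\tau}$. By part (i) of that theorem, \eqref{onM} and Lemma \ref{lem:layers}, we can fix $\eps$ so small that:
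\begin{itemize}
\item the sets $\overline{\cR_j}$ are pairwise disjoint and do not meet $\Gamma_1$;
\item $S\cap M_j$ is contained in $T_j:=\cR_j\cap\{h_j>2\}$;
\item on $\cR_j$,
\begin{equation}\label{trans}
\dist\big(\nabla\psi,\spn\{\nabla\xi_j,\nabla\eta_j\}\big)\ge3c_0 .
\end{equation}
\end{itemize}
The compact set $Q=\overline\Omega\setminus\bigcup_jT_j$ contains $\Gamma_1$ and is disjoint from $S$.

\begin{lem}\label{lem:runge}
There is a function $H$, harmonic near $\overline\Omega$, such that
\begin{equation}\label{H}
|\nabla H-\nabla\psi|\le C\delta\ \text{ on }Q,\qquad\|\beta_0\partial_\nu H\|_\partial\le C\delta .
\end{equation}
\end{lem}

\begin{proof}
We first check that every component of $\R^n\setminus Q$ meets $\R^n\setminus\overline\Omega$. Otherwise some component $T$ of some $T_j$ would lie in $\overline\Omega$. By Theorem \ref{thm:wave}(i) we would have $\overline T\subset\cR_j$ and $h_j=2$ on $\partial T$. So $h_j$ would have a maximum in $T$, contrary to $\nabla h_j\ne0$.

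The rest is the usual proof of Runge's theorem. Let $\mathfrak m=\sum_{|\alpha|\le2}\partial^\alpha\mathfrak m_\alpha$, where the $\mathfrak m_\alpha$ are measures on $Q$. Suppose that $\mathfrak m$ annihilates $\cN(\cdot-y)$ for every $y\notin\overline\Omega$. Then $\cN*\mathfrak m$ is harmonic off $Q$ and vanishes off $\overline\Omega$. By analyticity it vanishes off $Q$. As $\psi_2$ is harmonic near $Q$, we get $\langle\mathfrak m,\psi_2\rangle=\langle\cN*\mathfrak m,\Delta\psi_2\rangle=0$.

By the Hahn--Banach theorem, some linear combination $H$ of the functions $\cN(\cdot-y)$, $y\notin\overline\Omega$, satisfies $|\partial^\alpha(H-\psi_2)|\le\delta$ on $Q$ for $|\alpha|\le2$. Since $\supp\beta_0\subset Q$, Lemma \ref{lem:layers}(c) gives \eqref{H}.
\end{proof}

\subsection{Determination of the potential}

Put
\[
\phi_\tau=H+\sum_j\re V_{j,\tau}\in C^\infty(\overline\Omega).
\]
Below, $o(1)$ denotes quantities that tend to $0$ uniformly as $\tau\to\infty$, all other choices being fixed.

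\begin{lem}\label{lem:lower}
We have $|\nabla\phi_\tau|\ge3c_0-C\delta-o(1)$ on $\overline\Omega$.
\end{lem}

\begin{proof}
Let $x\in\overline\Omega$. It lies in at most one $\cR_j$. There are three cases.

Suppose first that $x$ lies in none of the sets $\cR_j\cap\{h_j\ge\frac34\}$. Then $x\in Q$, and \eqref{w2} and \eqref{H} give $|\nabla\phi_\tau-\nabla\psi|\le C\delta+o(1)$. The claim follows from \eqref{c0}.

Suppose next that $x\in\cR_j$, $h_j\ge\frac34$ and $|E(w_j)|\le\sqrt\tau$. Then $h_j\le1+\frac{\log\tau}{2\tau}<2$, so again $x\in Q$. By \eqref{w3} and \eqref{H},
\[
\big|\nabla\phi_\tau-\nabla\psi-\re\big(\mu_jE(w_j)\nabla w_j\big)\big|\le C\delta+o(1).
\]
The vector $\re(\mu_jE(w_j)\nabla w_j)$ lies in $\spn\{\nabla\xi_j,\nabla\eta_j\}$. So the claim follows from \eqref{trans}.

Suppose finally that $x\in\cR_j$ and $|E(w_j)|>\sqrt\tau$. By \eqref{eik},
\[
\big|\re\big(\mu_jE(w_j)\nabla w_j\big)\big|=|\mu_j||E(w_j)||\nabla\xi_j| .
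\]
By \eqref{w3}, $|\nabla\phi_\tau|\ge c\sqrt\tau-\max_{\overline\Omega}|\nabla H|$ for large $\tau$, with $c>0$ independent of $\tau$. This tends to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pot}]
Solve the Neumann problem
\[
\Delta q=\Delta\phi_\tau\ \text{ in }\Omega,\qquad\partial_\nu q=\beta_0\partial_\nu H+c_\tau\beta_1\ \text{ on }\partial\Omega .
\]
Its solvability condition determines the constant:
\[
c_\tau=\int_\Omega\Delta\phi_\tau\,dx-\int_{\partial\Omega}\beta_0\partial_\nu H\,dS .
\]
The data are smooth, so $q\in C^\infty(\overline\Omega)$. By \eqref{w1}, \eqref{H} and the $W^{2,2n}$ estimate for the Neumann problem \cite{ADN}, we have $|\nabla q|\le C\delta+o(1)$ on $\overline\Omega$.

The function $\phi=\phi_\tau-q$ is harmonic. Near $\Gamma$ all $V_{j,\tau}$ vanish, and on $\Gamma$ we have $\beta_0=1$ and $\beta_1=0$. Hence $\partial_\nu\phi=0$ on $\Gamma$. By Lemma \ref{lem:lower}, $|\nabla\phi|\ge3c_0-C\delta-o(1)$. Since $C$ and $c_0$ do not depend on $\delta$, we can choose $\delta$ with $C\delta\le c_0$ at the outset, and take $\tau$ large at the end. Then $|\nabla\phi|\ge c_0$ on $\overline\Omega$.
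\end{proof}

\section{The Iteration Scheme and Its Linear Problem}

From now on $\phi$ solves \textit{PF} for $(D,\Sigma')$, and all norms are taken over $D$. We write $\nabla^kW$ for the family of all derivatives of order $k$. For $N>0$ put
\[
\langle W_1,W_2\rangle_N=\int_De^{-2N\phi}\,W_1\cdot W_2\,dx,\qquad|W|_N^2=\langle W,W\rangle_N .
\]
Constants $C_k$ do not depend on $N$, while constants $C_{k,N}$ may. The weight will give $C^\infty$ solutions under a smallness condition that does not depend on $k$.

\subsection{Recovering the velocity}

\begin{lem}\label{lem:dc}
Let $m$ be smooth and $U=(m,dm)$. Then
\begin{align}
\|\PP m\|_{H^{k+1}}&\le C_k\|U\|_{H^k}&&(k\ge0),\label{dc1}\\
|\nabla^{k+1}\PP m|_N&\le C_k|\nabla^kU|_N+C_{k,N}\|U\|_{H^{k-1}}&&(k\ge1).\label{dc2}
\end{align}
\end{lem}

\begin{proof}
Every smooth field $v$ tangent to $\partial D$ satisfies the div-curl estimate (see \cite{BB})
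\[
\|v\|_{H^{k+1}}\le C_k\big(\|\di v\|_{H^k}+\|dv\|_{H^k}+\|v\|_{H^k}\big).
\]
We have $d\,\PP m=dm$ and $\|\PP m\|_{L^2}\le\|m\|_{L^2}$, so \eqref{dc1} follows by induction. For \eqref{dc2}, apply the estimate to $v=e^{-N\phi}\PP m$. All terms other than those of top order are bounded by $C_{k,N}\|\PP m\|_{H^k}$, to which \eqref{dc1} applies.
\end{proof}

\subsection{The linear problem}

Since $\nabla\phi\neq0$ on $\overline D$, there are $\delta_0\in(0,1]$ and $c_1>0$ such that
\begin{equation}\label{c1}
(\nabla\phi+v)\cdot\nabla\phi\ge c_1\qquad\text{whenever }\|v\|_{H^{k_0+1}}\le\delta_0 .
\end{equation}
Call $v$ \emph{admissible} if it is smooth, tangent to $\partial D$, and $\|v\|_{H^{k_0+1}}\le\delta_0$. For such $v$ the field $X=\chi(\nabla\phi+v)$ is tangent to $\partial D$. Since $\chi=\chi_0^2$,
\begin{equation}\label{sqrt}
|\nabla X|+|\nabla\chi|\le C\sqrt\chi .
\end{equation}
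Consider the linear equation
\begin{equation}\label{lin}
\cL_Xm+(1-\chi)m=g .
\end{equation}
The exterior derivative commutes with the Lie derivative, so \eqref{lin} implies
\[
\cL_X\,dm+(1-\chi)\,dm-d\chi\wedge m=dg .
\]
Thus $U=(m,dm)$ satisfies
\begin{equation}\label{P}
\cP_vU:=X\cdot\nabla U+(1-\chi)U+\mathcal A(\nabla X,\nabla\chi)U=G:=(g,dg),
\end{equation}
where the matrix $\mathcal A$ depends linearly on its arguments, with constant coefficients. No second derivative of $v$ appears in \eqref{P}.

\begin{lem}\label{lem:lin}
For admissible $v$ and smooth $g$, equation \eqref{lin} has a unique smooth solution. Moreover, every smooth $W$ satisfies
\begin{equation}\label{low}
\|W\|_{H^k}\le C\|\cP_vW\|_{H^k}\qquad(0\le k\le k_0).
\end{equation}
For $k>k_0$ and $N$ larger than some $N_k$, it satisfies
\begin{equation}\label{high}
\begin{aligned}
|\nabla^kW|_N\le{}&C_kN^{-1/2}\|W\|_{L^\infty}|\nabla^{k+1}v|_N\\
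&+C_{k,N}\big(\|\cP_vW\|_{H^k}+(1+\|v\|_{H^k})\|W\|_{H^{k-1}}\big).
\end{aligned}
\end{equation}
The constants do not depend on $v$.
\end{lem}

\begin{proof}
\textbf{Step 1: the energy inequality.} By Leibniz' rule,
\[
\nabla^k\cP_vW=X\cdot\nabla\nabla^kW+(1-\chi)\nabla^kW+\mathcal A_k\nabla^kW+R_k .
\]
Here $|\mathcal A_k|\le C_k\sqrt\chi$ by \eqref{sqrt}, and $R_0=0$. The remainder $R_k$ is a sum of products of a derivative of order $i$ of $(X,\chi)$ and a derivative of order $j$ of $W$, with $j\le k-1$ and $i+j\le k+1$. Since $X$ is tangent to $\partial D$, every smooth $Y$ satisfies
\[
\langle X\cdot\nabla Y,Y\rangle_N=\int_De^{-2N\phi}\big(NX\cdot\nabla\phi-\tfrac12\di X\big)|Y|^2\,dx .
\]
By \eqref{c1}, $X\cdot\nabla\phi\ge c_1\chi$. If $N\ge N_k:=2(1+C_k^2)/c_1$, then
\[
1-\chi+c_1N\chi-C_k\sqrt\chi\ge\tfrac34+\tfrac12c_1N\chi .
\]
Therefore, for $N\ge N_k$,
\begin{equation}\label{en}
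\tfrac34|\nabla^kW|_N^2+\tfrac12c_1N|\sqrt\chi\,\nabla^kW|_N^2\le\langle\nabla^k\cP_vW-R_k,\nabla^kW\rangle_N .
\end{equation}

\textbf{Step 2: the estimates.} Recall that $\|ab\|_{L^2}\le C\|a\|_{H^{r_1}}\|b\|_{H^{r_2}}$ if $r_1,r_2\ge0$ and $r_1+r_2>\frac n2$.

Let $1\le k\le k_0$. The two factors of a term of $R_k$ are measured in $H^{k_0+1-i}$ and $H^{k-1-j}$. The sum of these orders is at least $k_0-1>\frac n2$. So $\|R_k\|_{L^2}\le C\|W\|_{H^{k-1}}$. Now \eqref{low} follows from \eqref{en} with a fixed $N$, by induction on $k$.

Let $k>k_0$. Write $R_k=R_k'+R_k''$, where $R_k'$ consists of the terms in which $k+1$ derivatives fall on $v$. Then
\[
|R_k'|\le C_k\,\chi\,|\nabla^{k+1}v|\,|W| .
\]
In $R_k''$ at most $k$ derivatives fall on $v$, and $(k-i)+(k-1-j)\ge k-2>\frac n2$. So
\[
\|R_k''\|_{L^2}\le C_k(1+\|v\|_{H^k})\|W\|_{H^{k-1}} .
\]
By Young's inequality and $\chi\le\sqrt\chi$,
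\[
|\langle R_k',\nabla^kW\rangle_N|\le\tfrac12c_1N|\sqrt\chi\,\nabla^kW|_N^2+C_kN^{-1}\|W\|_{L^\infty}^2|\nabla^{k+1}v|_N^2 .
\]
Inserting these bounds in \eqref{en} gives \eqref{high}.

\textbf{Step 3: existence.} The flow of $X$ preserves $\overline D$. So the problem
\[
\partial_t\tilde m+\cL_X\tilde m+(1-\chi)\tilde m=0,\qquad\tilde m|_{t=0}=g,
\]
has a smooth solution for all $t\ge0$, given by the method of characteristics. The pair $W=(\tilde m,d\tilde m)$ satisfies $\partial_tW+\cP_vW=0$. By \eqref{en} with $N=N_k$,
\[
\tfrac12\tfrac d{dt}|\nabla^kW|_N^2\le-\tfrac34|\nabla^kW|_N^2+C_{k,v}\|W\|_{H^{k-1}}|\nabla^kW|_N ,
\]
where the last term is absent for $k=0$. By induction on $k$, $\|W(t)\|_{H^k}=O(e^{-t/2})$ for every $k$. Hence $m=\int_0^\infty\tilde m\,dt$ is a smooth solution of \eqref{lin}. It is unique by \eqref{low}.
\end{proof}

The iteration scheme is now the following. Put $m_0=0$. If $v_j:=\PP m_j$ is admissible, let $m_{j+1}$ be the solution of \eqref{lin} with $v=v_j$. With $U_j=(m_j,dm_j)$ we then have
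\begin{equation}\label{it}
\cP_{v_j}U_{j+1}=G .
\end{equation}

\section{Boundedness and Convergence of the Iteration}

Put $\sigma=\|g\|_{H^{k_0+1}}$.

\begin{lem}\label{lem:contr}
There is $\sigma_0>0$ such that, for $\sigma\le\sigma_0$, all $v_j$ are admissible and
\begin{gather}
\|U_j\|_{H^{k_0}}+\|v_j\|_{H^{k_0+1}}\le C\sigma\qquad(j\ge0),\label{bd}\\
\|U_{j+1}-U_j\|_{L^2}\le\tfrac12\|U_j-U_{j-1}\|_{L^2}\qquad(j\ge1).\label{ct}
\end{gather}
\end{lem}

\begin{proof}
If $v_j$ is admissible, then \eqref{it}, \eqref{low} and \eqref{dc1} give \eqref{bd} for the index $j+1$, with $C$ independent of $j$. So $v_{j+1}$ is admissible if $C\sigma_0\le\delta_0$.

Subtracting two consecutive equations \eqref{it} gives
\[
\cP_{v_j}(U_{j+1}-U_j)=(\cP_{v_{j-1}}-\cP_{v_j})U_j .
\]
Use \eqref{low} and \eqref{dc1} with $k=0$, and the embedding $H^{k_0}\subset C^1(\overline D)$. We obtain
\[
\|U_{j+1}-U_j\|_{L^2}\le C\|v_j-v_{j-1}\|_{H^1}\|U_j\|_{C^1}\le C\sigma\|U_j-U_{j-1}\|_{L^2}.
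\]
This is \eqref{ct} if $\sigma_0$ is small.
\end{proof}

\begin{lem}\label{lem:smooth}
For $\sigma\le\sigma_0$, the sequence $(U_j)$ is bounded in $H^k$ for every $k$.
\end{lem}

\begin{proof}
For $k\le k_0$ this is \eqref{bd}. Let $k>k_0$, and suppose that $(U_j)$ is bounded in $H^{k-1}$. By \eqref{dc1}, $(v_j)$ is bounded in $H^k$. By \eqref{bd}, $\|U_j\|_{L^\infty}\le C$. Apply \eqref{high} to \eqref{it}, and estimate $|\nabla^{k+1}v_j|_N$ by \eqref{dc2}. This gives
\[
|\nabla^kU_{j+1}|_N\le C_kN^{-1/2}|\nabla^kU_j|_N+B_{k,N},
\]
where $C_k$ depends on neither $N$ nor $j$, and $B_{k,N}$ does not depend on $j$. Fix $N\ge N_k$ with $C_kN^{-1/2}\le\frac12$. Since $U_0=0$, we get $|\nabla^kU_j|_N\le2B_{k,N}$ for all $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nl}]
By \eqref{ct}, the sequence $(m_j)$ converges in $L^2$. By Lemma \ref{lem:smooth} and interpolation, it converges in every $H^k$ to some $m\in C^\infty(\overline D;\R^n)$. Passing to the limit in \eqref{lin} shows that $m$ solves \eqref{imp}. The estimate for $\PP m$ follows from \eqref{bd}.
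\end{proof}

This also completes the proof of Theorem \ref{thm:main}.

\end{document}
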